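\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hcurl}{H_{\mathrm{curl}}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{Infinitely many frequencies do not determine\\ bounded parameters in Maxwell's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse boundary value problem for Maxwell's equations with isotropic parameters that are only bounded above and below. We show that uniqueness fails in this class even when the Cauchy data are known at infinitely many frequencies. For every set of frequencies with $\sum 1/\omega<\infty$ we construct one lossless shell, with contrast bounded by an absolute constant, such that the data at all these frequencies are independent of the material inside the shell. The main step is a perfect shield whose thickness is comparable to the wavelength, however large the shielded region is.
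\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain occupied by an isotropic medium with permeability $\mu$, permittivity $\varepsilon$ and conductivity $\sigma$. At the frequency $\omega>0$ the electric and magnetic fields satisfy
\begin{equation}\label{eq:ME}
\nabla\wedge E-i\omega\mu H=0,\qquad \nabla\wedge H+i\omega(\varepsilon+i\sigma/\omega)E=0 .
\end{equation}
We call the parameters \emph{bounded} if they are real functions in $L^\infty(\Omega)$, if $\mu$ and $\varepsilon$ have positive lower bounds, and if $\sigma\ge0$. Writing $\Hcurl$ for the space of $L^2$ fields with curl in $L^2$, the boundary measurements form the Cauchy data set
\[
C(\mu,\varepsilon,\sigma;\omega)=\big\{(\nu\wedge E|_{\partial\Omega},\nu\wedge H|_{\partial\Omega}) : (E,H)\in\Hcurl(\Omega)^2\text{ solves }\eqref{eq:ME}\big\}.
\]
Pichler \cite{P} proved that this set, at a single frequency, determines Lipschitz parameters with given boundary values. One would like to know whether regularity is needed at all and, if it is, whether measuring at more frequencies can replace it. Our result is the following.

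\begin{theorem}\label{thm:main}
There is an absolute constant $C_o$ with the following property. Let $\mathcal W\subset(0,\infty)$ be a finite or countable set with
\[
\sum_{\omega\in\mathcal W}\frac1\omega<\infty ,
\]
let $Q'\Subset Q$ be concentric open cubes with parallel sides, and let $\mu_o,\varepsilon_o>0$. Then there are a number $q_o>0$ and a measurable function $q$ on $Q\setminus Q'$, with $q_o\le q\le C_oq_o$, such that the following holds. If $\Omega\supset\overline Q$, and two sets of bounded parameters agree in $\Omega\setminus Q'$ and equal $(\mu_oq,\varepsilon_oq,0)$ in $Q\setminus Q'$, then
\[
C(\mu_1,\varepsilon_1,\sigma_1;\omega)=C(\mu_2,\varepsilon_2,\sigma_2;\omega)\qquad\text{for every }\omega\in\mathcal W .
\]
\end{theorem}

Nothing is assumed about the two media in $Q'$, and both may be homogeneous near $\partial\Omega$. The set $\mathcal W$ may be, for instance, $\{j^s:j\in\mathbb N\}$ with any $s>1$. We prove in fact that every solution for one medium agrees outside $Q$ with a solution for the other, so scattering measurements do not distinguish them either. The theorem has limits. It does not cover all frequencies at once, our $q$ is discontinuous, and both $\mu$ and $\varepsilon$ vary. We do not know whether uniqueness holds for data at all frequencies, for continuous parameters, or for bounded parameters with constant $\mu$.

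The question goes back to Calder\'on \cite{C}, who posed its static version for bounded measurable conductivities. In the plane uniqueness holds in that class \cite{AP}. In higher dimensions it was proved for smooth conductivities in \cite{SU}, for $C^1$ conductivities in \cite{HT} and for Lipschitz conductivities in \cite{CR}. The recent preprints \cite{CJLT,L} reach $W^{1,2}$ and certain H\"older classes. For Maxwell's equations the problem was formulated in \cite{SIC}. Uniqueness was shown for smooth parameters in \cite{OPS,OS}, for $C^1$ parameters in \cite{CZ}, and for Lipschitz parameters in \cite{P}.

The closest result in the opposite direction is \cite{OAI}, where two bounded scalar conductivities in three dimensions with the same Dirichlet-to-Neumann map are constructed; \cite{CJLT} gives such examples in $W^{s,p}$ for $sp<1/2$. In \cite{OAI} all solutions share a common average on a nested family of shrinking cells, and the conductivity is then changed by a substitution of the form $u\mapsto u/w$. We know of no analog of this substitution for \eqref{eq:ME}. Transformation optics does hide open sets, but with anisotropic parameters that degenerate \cite{GLU,PSS,GKLU}, and its regular isotropic versions are approximate \cite{GT}. Our shell is regular and isotropic and hides its content exactly, although we do not claim that the shell itself is invisible.

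When $\mu$ and $\varepsilon$ are proportional, \eqref{eq:ME} splits into two equations of the form $\nabla\wedge F=k\gamma F$. We construct a shield for one such equation and place infinitely many shields around each other. This requires the thickness to shrink like $1/\omega$ while the contrast stays bounded. The shield is made of cells that become smaller toward its inner surface. In each cell we choose $\gamma$ so that finitely many solutions have exactly prescribed boundary values. These solutions fit together like the elements of a finite element scheme, and there are enough of them to absorb every source in the interior. Passive cells alone do not allow us to end a thin shield on the outside, so the outermost cells contain resonant balls, which act as negative resistors.

We use several ideas from elsewhere. Solutions that die out through a cascade of scales go back to Pli\'s and Miller \cite{Pl,M}, see also \cite{D}, and their use as test functions in the inverse problem appears in \cite{OAI}. Networks are realized by high contrast media in \cite{CS,MS}. Kirchhoff's law for several potentials is the equilibrium condition of a web under tension \cite{BMMS}, and our reference network is an average of power diagrams \cite{A}. The weighted estimate in Section \ref{sec:apriori} follows the localization argument of \cite{MP}. The resonant fields are those of \cite{CK}, and the outer cells imitate the boundary with vanishing normal fluxes of \cite{LS}.

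In Section \ref{sec:aux} we introduce the first order equation and state the results on the shield and on a single cell. Section \ref{sec:net} solves the cell problem for a resistor network, Section \ref{sec:apriori} proves an estimate for a medium imitating this network, and Section \ref{sec:cell} constructs the solutions in a cell. The shield is assembled in Section \ref{sec:shield}, and Theorem \ref{thm:main} is proved in Section \ref{sec:nonunique}.

\section{An auxiliary first order equation}\label{sec:aux}

Where $(\mu,\varepsilon,\sigma)=(\mu_oq,\varepsilon_oq,0)$, the system \eqref{eq:ME} is equivalent to
\begin{equation}\label{eq:split}
\nabla\wedge F^\pm=\pm\kappa qF^\pm,\qquad F^\pm=\sqrt{\varepsilon_o}\,E\pm i\sqrt{\mu_o}\,H,\qquad \kappa=\omega\sqrt{\varepsilon_o\mu_o}.
\end{equation}
These equations have real coefficients, so we work with real fields until Section \ref{sec:nonunique}. Most of the paper is devoted to the next result. Its constants do not depend on $n$.

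\begin{theorem}\label{thm:shield}
There are constants $K>1$ and $k_o>0$ with the following property. Let $n\ge1$ be an integer and $D=\{|x|_\infty<n\}$. There are a number $k$ of any prescribed sign with $k_o/2\le|k|\le k_o$, and a measurable function $\gamma$ with $K^{-1}\le\gamma\le K$ and $\gamma=1$ in $D$, such that for every $J\in L^2(D)^3$, extended by zero, the equation
\[
\nabla\wedge F=k(\gamma F+J)
\]
has a solution $F\in\Hcurl(\R^3)$ with compact support in $\{|x|_\infty<n+3\}$.
\end{theorem}

We regard $F$ as a $1$-form and $\gamma F$ as a $2$-form. An orientation preserving bi-Lipschitz change of variables then turns $\nabla\wedge F=k\gamma F$ into $\nabla\wedge F=k\gamma GF$, where $G$ is a bounded, symmetric, uniformly positive matrix function.

Let $P\subset\R^3$ be a bounded, connected and simply connected smooth domain, whose boundary may be disconnected. Consider smooth functions $f,g:\partial P\to\R^N$ and smooth $1$-forms $a=(a_1,\dots,a_N)$ on $\partial P$. We call these data \emph{admissible} if
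\begin{itemize}
\item[(A1)] $1,f_1,\dots,f_N$ are linearly independent;
\item[(A2)] $g(x)=\int_{\partial P}\Pi(x,x')\big(f(x)-f(x')\big)\,dS(x')$ for a symmetric measurable kernel $\Pi$ that is bounded above and below by positive constants;
\item[(A3)] $da=g\,dS$, and $\int_{\partial P}a_l\wedge a_m=0$ for all $l,m$.
\end{itemize}

\begin{proposition}\label{prop:cell}
Given $P$, $G$ and admissible data, there are $K,k_o>0$ such that for $0<|k|\le k_o$ one can find a measurable $\gamma$ with $K^{-1}\le\gamma\le K$ and fields $F_1,\dots,F_N\in\Hcurl(P)$ with $\|F_l\|_{L^2}\le K$, such that $\nabla\wedge F_l=k\gamma GF_l$ and $F_l$ has the tangential trace $df_l+ka_l$.
\end{proposition}

We will check (A2) by attaching the boundary to finitely many interior junctions.

\begin{lemma}\label{lem:hubs}
Suppose that there are finitely many points $p_l\in\R^N$, numbers $c_{lm}=c_{ml}>0$ and bounded functions $c_l\ge0$ on $\partial P$ such that
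\begin{equation}\label{eq:hubs}
g=\sum_lc_l(f-p_l),\qquad \int_{\partial P}c_l(f-p_l)\,dS=\sum_mc_{lm}(p_l-p_m).
\end{equation}
Suppose also that outside a set on which $\sum c_l$ has a positive lower bound, $f$ takes values in the convex hull of the $p_l$. Then \emph{(A2)} holds.
\end{lemma}

\begin{proof}
Outside that set write $f=\sum w_lp_l$ with measurable convex weights, and put $w_l=0$ on it. Replacing $c_l$ by $c_l+\epsilon w_l$ and $c_{lm}$ by $c_{lm}-\epsilon\int w_lw_m$ preserves \eqref{eq:hubs}. So we may assume that $\sum c_l$ has a positive lower bound everywhere. The second identity reads $\sum_mM_{lm}p_m=\int c_lf$, where $M$ is symmetric with negative off-diagonal entries and row sums $\int c_l$. Hence $M^{-1}$ has positive entries and $\sum_m(M^{-1})_{lm}\int c_m=1$. Take $\Pi(x,x')=\sum c_l(x)(M^{-1})_{lm}c_m(x')$.
\end{proof}

\section{A resistor network}\label{sec:net}

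In this section and the next two we fix $P$, $G$ and admissible data. Small parameters $\eta$, $\rho_o$, $\delta$, $k$ will be chosen in this order. In this section constants may depend on $\eta$, but not on $\rho_o$.

Let $\rho$ be the distance to $\partial P$. Choose a smooth extension $\tilde f$ of $f$ with $\partial_\nu\tilde f=g$, and set $\bff(x)=(x,\tilde f(x))$. We write $\lambda=(\lambda^1,\lambda^2)$ for vectors in $\R^3\times\R^N$ and measure them at $x\in P$ by means of
\[
T_x\lambda=\big(\lambda^1,\ \rho(x)^{-1/2}(\lambda^2-D\tilde f(x)\lambda^1)\big).
\]
The matrices $T_x^{-1}$ are bounded, and
\begin{equation}\label{eq:T}
\|T_xT_{x'}^{-1}\|\le C\big(1+|x-x'|/\rho(x)\big).
\end{equation}

We begin with the algebraic fact that lets us correct errors by changing conductances.

\begin{lemma}\label{lem:rigid}
Let $p_i\in\R^d$ be finitely many points with weights $m_i>0$ and nondegenerate covariance. If $|\lambda_i|\le m_i$, $\sum\lambda_i=0$ and $\sum\lambda_i\otimes p_i$ is symmetric, then $\lambda_i=\sum_jt_{ij}(p_i-p_j)$, where $t_{ij}=t_{ji}$ is linear in $\lambda$ and $|t_{ij}|\le Cm_im_j$. Here $C$ depends only on upper bounds for $|p_i|$ and $(\sum m_i)^{\pm1}$ and on a lower bound for the covariance.
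\end{lemma}

\begin{proof}
After an affine change and a normalization, $\sum m_i=1$, $\sum m_ip_i=0$ and $\sum m_ip_i\otimes p_i=I$. With $S=\sum\lambda_i\otimes p_i$, take
$t_{ij}=m_im_j\,p_i\cdot Sp_j-m_j\lambda_i\cdot p_j-m_i\lambda_j\cdot p_i$. Then $\sum_jt_{ij}=0$ and $\sum_jt_{ij}p_j=-\lambda_i$.
\end{proof}

\subsection{The network}

Let $\eta\le10^{-4}$ and put $\ell=\eta\rho$, $\mathcal C=\{x\in P:\rho\le\rho_o\}$ and $\Sigma=\{\rho=\rho_o\}$. Let $\mathcal V\subset\mathcal C$ be a maximal set with $|v-w|\ge\min\{\ell(v),\ell(w)\}$ for $v\neq w$. Every $x\in\mathcal C$ is within $\ell(x)$ of $\mathcal V$, and
\begin{equation}\label{eq:sum}
\sum_{w\in\mathcal V,\ |w-v|\le5\rho(v)}\rho(w)^s\le C_s\,\rho(v)^s\qquad(s>2).
\end{equation}
Let $\psi_v$ be the distribution function of the uniform measure on $[0,10^4\ell(v)^2]$. For $x\in\mathcal C$ and $v\ne w$ set
\begin{align*}
\chi_v(x)&=\int_\R\psi_v'(t+|x-v|^2)\prod_{u\ne v}\psi_u(t+|x-u|^2)\,dt,\\
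\Gamma_{vw}(x)&=2\int_\R\psi_v'(t+|x-v|^2)\,\psi_w'(t+|x-w|^2)\prod_{u\ne v,w}\psi_u(t+|x-u|^2)\,dt .
\end{align*}
The integrands vanish for $t<-\ell(x)^2$, and for larger $t$ we have $\psi_u(t+|x-u|^2)=1$ when $|x-u|>200\ell(x)$. So only boundedly many points, all within $200\ell(x)$ of $x$, take part. The sum of the first integrands is the $t$-derivative of the full product, and substituting $t-|x-v|^2$ for $t$ makes it easy to differentiate in $x$. We obtain
\begin{equation}\label{eq:chi}
\sum_v\chi_v=1,\qquad \nabla\chi_v=\sum_w\Gamma_{vw}(v-w),\qquad 0\le\Gamma_{vw}=\Gamma_{wv}\le C\ell^{-2}.
\end{equation}
The range $2500\ell(x)^2\le t\le5000\ell(x)^2$ shows that $\chi_v(x)\ge c$ and $\Gamma_{vw}(x)\ge c\ell(x)^{-2}$ if $v,w$ are within $50\ell(x)$ of $x$. Thus $c_{vw}=\int_{\mathcal C}\Gamma_{vw}\,dx$ satisfies $c_{vw}\le C\ell(v)$, with $c_{vw}\ge c\ell(v)$ if $|v-w|\le40\ell(v)$, and
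\begin{equation}\label{eq:equil}
\sum_wc_{vw}(v-w)=\int_\Sigma\chi_v\nabla\rho\,dS .
\end{equation}

Put $N_1=N+1$ and $s=\rho^{3/2}$, and let $\xi_0,\dots,\xi_N$ be the vertices of a simplex in $\R^N$ with barycenter $0$. The \emph{nodes} are the pairs $i=(v,j)$ with $v\in\mathcal V$ and $0\le j\le N$. We give them the potentials and weights
\[
p_i=\bff(v)+\big(0,s(v)\xi_j\big),\qquad m_i=N_1^{-1}\int_\Sigma\chi_v\,dS .
\]
The finitely many nodes with $m_i>0$ are the \emph{top nodes}. If $v$ is within $40\ell(v)$ of $\Sigma$, then $m_i\ge c\rho_o^2$. The \emph{cluster} of $v$ consists of the nodes $(w,j)$ with $|w-v|\le10\ell(v)$. For $i$ in this cluster the points
\begin{equation}\label{eq:frame}
\rho(v)^{-1}T_v\big(p_i-\bff(v)\big)
\end{equation}
are bounded and have covariance bounded below. Indeed, the points $w$ spread over the first three directions and the $\xi_j$ over the others.

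Next we define conductances. Let $r_v=\sum_wc_{vw}\big(s(w)-s(v)-\nabla s(v)\cdot(w-v)\big)$. The bracket is comparable to $\rho(v)^{-1/2}(\rho(w)-\rho(v))^2$ up to an error $O(\rho(v)^{5/2})$, and some $w$ within $5\ell(v)$ of $v$ has $\rho(w)\le\rho(v)-\ell(v)$. Hence $r_v/s(v)$ is comparable to $\rho(v)$ when $\rho_o$ is small. We fix $\tau>0$ so small that
\[
d_v=(1-\tau)\,r_v/s(v)-\tau\sum_wc_{vw}
\]
is comparable to $\rho(v)$ too. The \emph{inner edges} join $(v,j)$ to $(w,j')$ with conductance
\[
c_{vw}\big((1-\tau)N_1^{-1}\delta_{jj'}+\tau N_1^{-2}\big)\quad\text{if }v\ne w,\ c_{vw}>0,\qquad\qquad d_vN_1^{-2}\quad\text{if }v=w,\ j\ne j'.
\]
In addition, any two top nodes $i=(v,j)$ and $i'=(w,j')$ are joined by a \emph{top edge} with conductance
\[
N_1^{-2}\int_\Sigma\int_\Sigma\chi_v(x)\chi_w(x')\,\Pi(\hat x,\hat x')\,dS\,dS,
\]
where $\hat x$ is the boundary point nearest to $x$. This is comparable to $m_im_{i'}$. We write $c_e$ for the conductance of an edge $e=ii'$ of either kind.

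\subsection{Correction of residuals}

A \emph{test sequence} $(\varphi_i)$ is one with $\varphi_{(v,j)}=\varphi(v)+O(\rho(v))$ for a Lipschitz function $\varphi$ on $\overline P$. For conductances $c'$ we put
\[
\mathcal N_{c'}(\varphi)=\sum_{e=ii'}c_e'(p_i-p_{i'})(\varphi_i-\varphi_{i'}).
\]
A \emph{load} is a finitely supported family of vectors $\lambda_i\in\R^3\times\R^N$, acting by $\lambda(\varphi)=\sum\lambda_i\varphi_i$. A \emph{residual of size $\epsilon$} is a sum $\mathcal R=\lambda_*+\sum_v\lambda_v$ of loads, where $\lambda_*$ is supported on the top nodes, $\lambda_v$ is supported in the cluster of $v$, and
\begin{equation}\label{eq:res}
|\lambda_{*,i}^2|\le\epsilon m_i,\qquad \sum_i\lambda_{v,i}^1=0,\qquad |T_v\lambda_{v,i}|\le\epsilon\rho(v)^2 .
\end{equation}
No bound is imposed on $\lambda_*^1$. By \eqref{eq:res}, $|\sum_i\lambda_{v,i}|\le C\epsilon\rho(v)^{5/2}$, so $\lambda_v(\varphi)=O(\rho(v)^{5/2})$. All series over the network below converge absolutely by \eqref{eq:sum}.

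\begin{lemma}\label{lem:base}
$\mathcal N_c(\varphi)-\int_{\partial P}(\nu,g)\varphi\,dS$ is a residual of size $C\rho_o^{1/2}$.
\end{lemma}

\begin{proof}
Put $\bar\varphi_v=N_1^{-1}\sum_j\varphi_{(v,j)}$ and $\varphi_v^*=N_1^{-1}\sum_j\varphi_{(v,j)}\xi_j$. Using $\sum\xi_j=0$ and the definition of $d_v$, the inner edges contribute
\[
\sum_{\{v,w\}}c_{vw}\big(\bff(v)-\bff(w)\big)(\bar\varphi_v-\bar\varphi_w)+(1-\tau)\sum_v(0,\varphi_v^*)\,\nabla s(v)\cdot\sum_wc_{vw}(v-w).
\]
By \eqref{eq:equil} the second sum is a load on the top nodes bounded by $C\rho_o^{1/2}m_i$. In the first sum we write $c_{vw}=\int\Gamma_{vw}(x)\,dx$ and replace $\bff(v)-\bff(w)$ by $D\bff(x)(v-w)$. The error at a node $(v,j)$ has first component zero and second component $O(\rho(v)^3)$, which gives a residual of size $C\rho_o^{1/2}$. By \eqref{eq:chi}, with $\hat\varphi=\sum\bar\varphi_v\chi_v$, what remains is
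\[
\int_{\mathcal C}\nabla\bff\cdot\nabla\hat\varphi=\int_{\partial P}(\nu,g)\varphi\,dS+\int_\Sigma(\nabla\bff\cdot\nabla\rho)\hat\varphi\,dS-\int_{\mathcal C}(0,\Delta\tilde f)\hat\varphi .
\]
The last term is an error of the same kind. The integral over $\Sigma$ is a load on the top nodes with second component $-N_1^{-1}\int_\Sigma\chi_v\,g(\hat x)\,dS+O(\rho_om_i)$. For a top node, $p_i^2=f(\hat x)+O(\rho_o)$ on the support of $\chi_v$. So by (A2) the top edges cancel this second component up to $O(\rho_om_i)$.
\end{proof}

Write $u_i=p_i^2$, and let $\bar u$ be the mean of the $u_i$ with weights $m_i$. By (A1) the matrix $\mathsf C=\sum m_i(u_i-\bar u)\otimes(u_i-\bar u)$ is bounded below for small $\rho_o$. The vectors $\pi_i=m_i\mathsf C^{-1}(u_i-\bar u)$ satisfy $\sum\pi_i=0$ and $\sum\pi_i\otimes u_i=I$.

\begin{proposition}\label{prop:net}
There is $\epsilon_o>0$ such that the following holds for small $\rho_o$. For every residual $\mathcal R$ of size $\epsilon_o$ there are conductances $c_e'\in[c_e/2,2c_e]$, a vector $\Phi\in\R^N$, an antisymmetric matrix $\Lambda$ with $|\Lambda|\le1$, and vectors $b_i\in\R^3$ at the top nodes, such that
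\begin{equation}\label{eq:net}
\mathcal N_{c'}(\varphi)+\mathcal R(\varphi)=\int_{\partial P}(\nu,g)\varphi\,dS+\sum_{i\ \mathrm{top}}\big(b_i,\ m_i\Phi+\Lambda\pi_i\big)\varphi_i
\end{equation}
for all test sequences. The map $(\lambda_*,(\lambda_v))\mapsto(c',\Lambda)$ is continuous for pointwise convergence.
\end{proposition}

\begin{proof}
Add the residual of Lemma \ref{lem:base} to $\mathcal R$. We get a residual $\lambda_*+\sum\lambda_v$ of size $\epsilon=\epsilon_o+C\rho_o^{1/2}$, which we cancel by changing the conductances.

If $\rho(v)\le\rho_o-3\ell(v)$, choose a \emph{parent} $v'\in\mathcal V$ with $|v'-v|\le5\ell(v)$ and $\rho(v')\ge\rho(v)+\ell(v)$. Call the other points roots. Write $w\preceq v$ if $w=v$ or $w$ is a descendant of $v$. Then $|w-v|\le5\rho(v)$, and \eqref{eq:T} and \eqref{eq:res} give
\[
\Big|\sum_iT_v\lambda_{w,i}\Big|\le C\epsilon\,\frac{\rho(w)^{5/2}}{\rho(v)^{1/2}},\qquad
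\Big|\sum_iT_v\lambda_{w,i}\otimes T_v\big(p_i-\bff(v)\big)\Big|\le C\epsilon\big(\rho(w)^3+\rho(v)^{1/2}\rho(w)^{5/2}\big).
\]
For the second bound we split $p_i-\bff(v)$ at $\bff(w)$. By \eqref{eq:sum} the sums over $w\preceq v$ are at most $C\epsilon\rho(v)^2$ and $C\epsilon\rho(v)^3$. Since the points \eqref{eq:frame} are nondegenerate, there is a load $\mu_v$ on the cluster of $v$, depending linearly on the residual, that has the same sum and the same moment $\sum_i\mu_{v,i}\otimes p_i$ as $\sum_{w\preceq v}\lambda_w$. It satisfies the conditions on $\lambda_v$ in \eqref{eq:res} with $C\epsilon$ in place of $\epsilon$. Now
\[
\sum_v\lambda_v=\sum_v\Big(\lambda_v-\mu_v+\sum_{w'=v}\mu_w\Big)+\sum_{v\ \mathrm{root}}\mu_v ,
\]
where the inner sum is over the children of $v$. Each bracket has vanishing sum and moment, and is supported on nodes within $16\ell(v)$ of $v$. Any two of these are joined by an inner edge of conductance at least $c\rho(v)$. By Lemma \ref{lem:rigid} in the coordinates \eqref{eq:frame}, the bracket is cancelled by changing these conductances by at most $C\epsilon\rho(v)$. Each edge is changed boundedly many times.

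We are left with $\lambda_*+\sum_{\mathrm{root}}\mu_v$. This is a load $\lambda$ on the top nodes with $|\lambda_i^2|\le C\epsilon m_i$. Let $\Phi=\sum\lambda_i^2/\sum m_i$, and let $\Lambda$ be the antisymmetric part of $\sum\lambda_i^2\otimes(u_i-\bar u)$. Lemma \ref{lem:rigid} applies to $\lambda_i^2-m_i\Phi-\Lambda\pi_i$ and the points $u_i$. It cancels this load by changing the top conductances by at most $C\epsilon m_im_{i'}$. The remaining first components define the $b_i$. The required bounds hold when $\epsilon$ is small, and continuity follows by dominated convergence.
\end{proof}

\section{A priori estimate}\label{sec:apriori}

We now build a medium that imitates the network. Until $\eta$ is fixed in Lemma \ref{lem:apriori}, constants referring to $\{\rho<\rho_o/2\}$ depend only on $N$ and $G$. This is possible because the number of nodes within $10^3\ell$ of a point is bounded in terms of $N$.

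For the nodes $i=(v,j)$ choose, one after another, points $x_i\in B(v,\ell(v))$ at distance at least $c\ell$ from all points, lines and planes spanned by nearby points chosen earlier. A volume count shows that this can be done. The segments $[x_i,x_{i'}]$ of the inner edges are then $c\ell$-separated, unless they share an endpoint, where they meet at an angle of at least $c$. Surround each segment by a circular cylinder whose radius is a small fixed multiple of $\ell$, and let $R_e$ be its middle third. Let $V_i$ be the union of a small ball about $x_i$ and the adjacent outer thirds.

The top edges are finitely many. We realize them by disjoint thin tubes in $\{\rho>\rho_o/2\}$ that avoid the other pieces. Each contains a straight cylinder $R_e$, and its two remaining parts are added to the respective $V_i$. For top nodes, $V_i\subset\{\rho>\rho_o/2\}$.

Choose a locally finite Lipschitz partition of unity $\phi_i^0$ on $P$ with $\phi_i^0=1$ on $V_i$, such that on $R_e$, $e=ii'$, the functions $\phi_i^0$ and $\phi_{i'}^0$ are affine with sum $1$. In $\{\rho<\rho_o/2\}$ we require $\phi_i^0$ to be supported within $C\ell$ of $x_i$, with $|\nabla\phi_i^0|\le C/\ell$. On $R_e$ we replace $\phi_i^0$ by the minimizer of $\int_{R_e}G\nabla\phi\cdot\nabla\phi$ with the same values on the two end discs, and denote the minimum by $\mathrm{cap}_e$. We extend the correction by reflection and a cutoff to a slightly thicker cylinder, and subtract it from $\phi^0_{i'}$. This gives $H^1$ functions $\phi_i$ with sum $1$. For $c_e'\in[c_e/2,2c_e]$ define
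\begin{equation}\label{eq:gamma}
\gamma=\delta+\delta^{-1}\sum_i\mathbf 1_{V_i}+\sum_e\frac{c_e'}{\mathrm{cap}_e}\mathbf 1_{R_e}.
\end{equation}
For inner edges $\mathrm{cap}_e$ is comparable to $\ell$. So the last sum is bounded, and we take $\delta$ so small that it is at most $\delta^{-1}$.

Let $\mathcal X$ be the space of functions in $H_0^1(P)$ with mean zero on every $V_i$. We use the norms
\[
[\Theta]^2=\sup_{x_o\in P}\ \rho(x_o)^{-3}\int_{B(x_o,\rho(x_o)/2)}|\Theta|^2dx,\qquad \|\Theta\|_*=[T\Theta],
\]
the second for $(3+N)$-tuples of vector fields, on which $T_x$ acts pointwise. Both control the $L^2$ norm.

\begin{lemma}\label{lem:apriori}
Let $\eta$ be small, depending on $N$ and $G$. If $Z\in\mathcal X^{3+N}$ satisfies $\int\gamma G\nabla Z\cdot\nabla\psi=\int\Theta\cdot\nabla\psi$ for all $\psi\in\mathcal X$, then
\[
\|\gamma^{1/2}\nabla Z\|_*\le C\|\gamma^{-1/2}\Theta\|_*,
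\]
where $C$ does not depend on $\delta$ or $c'$.
\end{lemma}

\begin{proof}
Fix $x_o$. If $\rho(x_o)>\rho_o/8$, let $\zeta=1$. Otherwise let
\[
\zeta=\sum_i\Big(1+\frac{\min\{|x_i-x_o|,\rho_o/8\}}{\rho(x_o)}\Big)^{-3}\phi_i^0 .
\]
Then $\zeta$ is constant on each $V_i$ and on $\{\rho\ge\rho_o/3\}$, and $|\nabla\zeta|\le C\zeta/\rho$ with $C$ independent of $\eta$. For $z\in\mathcal X$ we apply Poincar\'e's inequality on $V_i$, on $V_i\cup R_e$, and on balls of radius $C\ell$ containing some $V_i$. On each of these sets $\gamma$ is bounded below by the coefficient of the corresponding term of \eqref{eq:gamma}. Therefore
\[
\int\gamma|\nabla\zeta|^2z^2\le C\eta^2\int\gamma\zeta^2|\nabla z|^2 .
\]
Let $z$ be a component of $T_{x_o}Z$, and test its equation with $\zeta^2z\in\mathcal X$. For small $\eta$ the terms containing $\nabla\zeta$ are absorbed, and
\[
\int\gamma\zeta^2|T_{x_o}\nabla Z|^2\le C\int\gamma^{-1}\zeta^2|T_{x_o}\Theta|^2 .
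\]
By \eqref{eq:T}, $\zeta^2\|T_{x_o}T_x^{-1}\|^2\le C(1+|x-x_o|/\rho(x_o))^{-4}$, where $C$ may now depend on $\rho_o$. A Whitney covering bounds the right-hand side by $C\rho(x_o)^3\|\gamma^{-1/2}\Theta\|_*^2$. On $B(x_o,\rho(x_o)/2)$ we have $\zeta\ge c$, and $T_x$ is comparable to $T_{x_o}$.
\end{proof}

We fix $\eta$ as in this lemma, and then $\rho_o$ as in Proposition \ref{prop:net}. Constants may depend on both from now on.

\section{Construction of solutions in a cell}\label{sec:cell}

We first need a vector potential that is small near the boundary. Write $\Hcurl^0$ for the fields with zero tangential trace.

\begin{lemma}\label{lem:pot}
There is a bounded linear operator $\mathcal A$ on $L^2(P)^3$ with $[\rho^{-1}\mathcal AB]\le C[B]$, such that $\mathcal AB\in\Hcurl^0(P)$ and $\nabla\wedge\mathcal AB=B$ whenever $B$ is divergence free with zero normal trace.
\end{lemma}

\begin{proof}
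Regard $B$ as a $2$-form. In boundary normal coordinates put $A_1=\int_0^\rho\iota_{\partial_\rho}B\,d\rho$, and let $\zeta$ be a cutoff supported in the coordinate collar and equal to $1$ near $\partial P$. The Cauchy--Schwarz inequality gives $[\rho^{-1}\zeta A_1]\le C[B]$. If the extension of $B$ by zero is closed, then $dA_1=B$, and
\[
B'=(1-\zeta)B-d\zeta\wedge A_1=B-d(\zeta A_1)
\]
is closed and supported in a fixed smooth simply connected domain $P'\Subset P$. On such a domain the curl maps $\Hcurl^0(P')$ onto the divergence free fields with zero normal trace \cite{ABDG}. For general $B$, define $B'$ by the first expression, project it orthogonally onto those fields, apply a bounded right inverse of the curl, and add $\zeta A_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
From now on $\varphi_i$ denotes the mean of $\varphi$ over $V_i$. Extend $a$ to a smooth $\R^N$-valued form $\sum_l\tilde a_l\,dx_l$ supported in $\{\rho<\rho_o/2\}$, with $\sum\tilde a_l\nu_l=0$ on $\partial P$. Since $\sum\pi_i=0$, there is an $N$-tuple $\bj$ of $L^2$ fields supported in $\{\rho\ge\rho_o/2\}$ with $\int\bj\cdot\nabla\varphi=\sum\pi_i\varphi_i$ for all $\varphi\in H^1(P)$.

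Set $\bU^0=\sum p_i\phi_i$. The bound on \eqref{eq:frame} gives $\|\nabla\bU^0\|_*\le C$. Since $(\bU^0-\bff)/\rho\in L^2$, we have $\bU^0-\bff\in H_0^1$. In the same way, if $\varphi$ is Lipschitz and $\check\varphi=\sum\varphi_i\phi_i$, then $\varphi-\check\varphi\in\mathcal X$.

\emph{Step 1: a linear problem.} Fix $c'$ with $c_e'\in[c_e/2,2c_e]$ and an antisymmetric $\Lambda$ with $|\Lambda|\le1$. For $Z\in\mathcal X^{3+N}$ and an $N$-tuple of fields $A$, put
\begin{gather*}
(Y,U)=\bU^0+Z,\qquad F=\nabla U+k\Big(\sum_l\tilde a_l\nabla Y_l+A\Big),\qquad \theta=\sum_l\nabla\tilde a_l\cdot\gamma G\nabla Y_l,\\
\mathcal L(\varphi)=\int\gamma G\nabla(Y,U)\cdot\nabla\varphi+k\Big(0,\int\gamma GA\cdot\nabla\varphi-\int\theta\varphi\Big).
\end{gather*}
We solve
\begin{equation}\label{eq:system}
\mathcal L(\psi)=0\quad(\psi\in\mathcal X),\qquad A=\mathcal A\Big(\gamma GF-\Lambda\bj-\sum_l\nabla\tilde a_l\wedge\nabla Y_l\Big).
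\end{equation}
Let first $k=0$. For $\psi\in\mathcal X$ and $e=ii'$, the integral $\int_{R_e}G\nabla\phi_i\cdot\nabla\psi$ depends only on the traces of $\psi$ on the end discs. By the trace and Poincar\'e inequalities it is at most $C\rho(x_i)^{1/2}\|\nabla\psi\|_{L^2(V_i\cup V_{i'})}$. Since $\nabla\bU^0=0$ on the $V_i$, it follows that
\[
\int\gamma G\nabla\bU^0\cdot\nabla\psi=\int(\delta G\nabla\bU^0+\Theta)\cdot\nabla\psi,
\]
with $\Theta$ supported in $\bigcup V_i$ and $\|\Theta\|_*\le C$. Lemma \ref{lem:apriori} gives $\|\gamma^{1/2}\nabla Z\|_*\le C\delta^{1/2}$, and the second equation then determines $A$.

For fixed $\delta$, the terms containing $k$ are perturbations of order $|k|$ in the norm $\|\nabla Z\|_*+[A/\rho]$. To see this, note that $\|(0,\gamma GA)\|_*\le C_\delta[A/\rho]$. Moreover, by Poincar\'e's inequality, $\int\theta\psi=\int\Theta_1\cdot\nabla\psi$ on $\mathcal X$, where $\Theta_1$ is linear in $\theta$ and $[\Theta_1/\rho]\le C[\theta]$. So a Neumann series solves \eqref{eq:system} for small $k$, with
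\[
\|\gamma^{1/2}\nabla Z\|_*\le C\delta^{1/2}+C_\delta|k|,\qquad [A/\rho]\le C_\delta .
\]
The system is also uniformly invertible in $H_0^1\times L^2$. If $c'$ converges edge by edge, then $\gamma$ converges boundedly almost everywhere. Hence $(Z,A)\in H_0^1\times L^2$ depends continuously on $(c',\Lambda)$.

\emph{Step 2: choice of the conductances.} For Lipschitz $\varphi$ we have
\[
\mathcal L(\varphi)=\mathcal L(\check\varphi)=\mathcal N_{c'}(\varphi)+\mathcal R(\varphi),\qquad \mathcal R(\varphi)=\int\Theta_2\cdot\nabla\check\varphi-k\int(0,\theta)\check\varphi,
\]
where $\Theta_2=\delta G\nabla\bU^0+\gamma G\nabla Z+k(0,\gamma GA)$ outside $\bigcup V_i$, and $\Theta_2=0$ in $\bigcup V_i$. Since $\gamma\le C$ outside $\bigcup V_i$, we have $\|\Theta_2\|_*\le C\delta^{1/2}+C_\delta|k|$.

We claim that $\mathcal R$ is a residual of size $C\delta^{1/2}+C_\delta|k|$. Divide $\{\rho<\rho_o/3\}$ into the sets of points nearest to each $v\in\mathcal V$. The integral of $\Theta_2\cdot\nabla\check\varphi$ over one such set is a load $\lambda$ with sum zero on nodes within $C\ell(v)$ of $v$, and $|T_v\lambda_i|\le C\|\Theta_2\|_*\rho(v)^2$. Telescoping along chains of neighboring points of $\mathcal V$, we write it as a bounded number of loads with sum zero supported in clusters. The integral over $\{\rho\ge\rho_o/3\}$ is a load on a fixed finite set of nodes, which we telescope along parents to the top nodes. The term with $\theta$ gives loads with first component zero and second component at most $C_\delta|k|\rho^3$. This proves the claim, and the loads depend continuously on $(c',\Lambda)$.

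Choose $\delta$, and then $k_o$, so that the size is at most $\epsilon_o$ for $|k|\le k_o$. Proposition \ref{prop:net} now defines a continuous map of the compact convex set $\prod_e[c_e/2,2c_e]\times\{\Lambda=-\Lambda^T:|\Lambda|\le1\}$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. At this point $\mathcal L(\varphi)$ equals the right-hand side of \eqref{eq:net} for all Lipschitz $\varphi$.

\emph{Step 3: removal of $\Phi$ and $\Lambda$.} Test the equation for $Y_l$ with $\tilde a_l\varphi$, which vanishes on the top nodes, and sum over $l$. As $\sum\tilde a_l\nu_l=0$, we get $-\int\theta\varphi=\int\gamma G\sum\tilde a_l\nabla Y_l\cdot\nabla\varphi$. So the equation for $U$ says that $B=\gamma GF-\Lambda\bj$ satisfies
\[
\int B\cdot\nabla\varphi=\int_{\partial P}g\varphi\,dS+\Phi\sum m_i\varphi_i .
\]
Taking $\varphi=1$ gives $\Phi=0$. Thus $B$ is divergence free with normal trace $g$. The field $\sum\tilde a_l\nabla Y_l$ has tangential trace $a$, because $Y-x\in H_0^1$, so its curl has normal trace $g$ as well. By Lemma \ref{lem:pot}, $\hat A=\sum\tilde a_l\nabla Y_l+A$ has tangential trace $a$ and curl $B$. Consequently $F$ has tangential trace $df+ka$, and $\nabla\wedge F=kB$.

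Finally, the matrix
\[
\int B_l\cdot F_m=\int_{\partial P}g_lf_m\,dS+k\int(\nabla\wedge\hat A_l)\cdot\hat A_m
\]
is symmetric by (A2) and (A3). So is $\int\gamma GF_l\cdot F_m$. Hence $\Lambda M$ is symmetric, where $M_{lm}=\int\bj_l\cdot F_m$. The mean of $U$ on $V_i$ is $u_i$, so $M=I+O(C_\delta|k|)$. The identity $\Lambda M+M^T\Lambda=0$ forces $\Lambda=0$ if $k_o$ is small. Then $B=\gamma GF$, which finishes the proof.
\end{proof}

\section{Construction of the shield}\label{sec:shield}

\subsection{The cells}

Tile $\{|x|_\infty\ge n+1\}$ by unit cubes. For $l\ge1$, tile $\{n+2^{-l}\le|x|_\infty\le n+2^{1-l}\}$ by cubes of side $2^{-l}$. Subdivide faces and edges where smaller cubes touch them. The barycentric subdivision of the resulting complex is a triangulation of $\R^3\setminus\overline D$, and our \emph{cells} are the dual cells of its vertices.

Each cell is a polyhedron that is star-shaped about its vertex. Its boundary is a sphere divided into faces, edges and corners, with three faces at each corner. Each corner belongs to four cells, any two of which share a face there. A cell is \emph{conducting} if its vertex has $|x|_\infty\le n+1$. It is \emph{resonant} if it is not conducting but meets a conducting cell. Both kinds lie in $\{|x|_\infty<n+3\}$. Let $\Omega_c$ be the interior of the union of $\overline D$ and the conducting cells. Its closure is a regular neighborhood of a cube, so its exterior is simply connected.

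To each cell $P$ and corner $z$ we assign the side length $h_P$, respectively $h_z$, of a nearby cube of the tiling. Up to translations and dyadic dilations, bounded neighborhoods of cells have only finitely many shapes, and the list does not depend on $n$. All choices below are local, and we make them alike for neighborhoods of the same shape. We will therefore use Proposition \ref{prop:cell} for only finitely many sets of data, which makes $K$ and $k_o$ absolute.

Identify each face with a regular polygon with unit sides by a piecewise smooth bi-Lipschitz map, compatibly along the edges. The boundary of a cell becomes a flat surface with cone points at the corners. Unfolding across the edges and rescaling the angles at the corners makes it a smooth sphere. Coning off a diffeomorphism with the unit sphere gives an orientation preserving bi-Lipschitz chart from the unit ball onto the cell. This chart is a diffeomorphism on some open set.

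On each face choose a smooth partition of unity $\chi_z$, indexed by the corners, with $\chi_z=1$ on a small sector at $z$. Near an edge $[z,z']$ we require $\chi_z=1-\chi_{z'}$ to be a fixed function of the coordinate along the edge. The $\chi_z$ are then smooth on the boundary of each cell $P$. The three sectors at $z$ form a disc $U_z\subset\partial P$.

\subsection{Conducting cells}

For each corner $z$ and each ordered pair of distinct conducting cells at $z$, choose a small disc inside the sector of their common face. We call it a \emph{port} from the first cell to the second, and take all ports disjoint. Each port carries a copy of a fixed smooth bump function $\beta$ with $0\le\beta\le1/2$. We use the area element of the polygons, scaled so that $\int\beta\,dS=1$.

Let $w_z$ be $h_z$ times the number of conducting cells at $z$. Our variables are numbers $y_{z,P}$, for conducting cells $P$ and corners $z\in P$, subject to
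\begin{equation}\label{eq:y}
\sum_{P\ni z}y_{z,P}=0,\qquad \sum_{z\in P}w_zy_{z,P}=0 .
\end{equation}
For a fixed cell $P$, let $\mathcal Y_P$ be the space of families $(y_{z,P'})_{z\in P,\,P'\ni z}$ that satisfy the first condition at the corners of $P$ and the second for $P$ itself. For $y\in\mathcal Y_P$ define on $\partial P$
\[
f_P(y)=-\sum_zy_{z,P}\,\chi_z+\sum_{\text{ports}}y_{z,P'}\,\beta,\qquad g_P(y)=\sum_{\text{ports}}\pm h_z\,y_{z,P'}\,\beta .
\]
Here $P'$ is the cell from which the port comes, and the sign is $+$ for ports into $P$. The functions $g_P$ of two adjacent cells are opposite on their common face, and
\begin{equation}\label{eq:flux}
\int_{U_z}g_P(y)\,dS=-w_zy_{z,P}.
\end{equation}

Take a basis of $\mathcal Y_P$, so that the $y_{z,P'}$, $f_P$ and $g_P$ become vector valued. If $f_P(y)$ is constant, the incoming ports show that $y=0$. This is (A1).

For (A2) we use Lemma \ref{lem:hubs} with the points $0$ and $b_z=-y_{z,P}$. On a port into $P$ we have $g_P=h_z(f_P-b_z)$, and we attach it to $b_z$ with density $h_z$. On a port out of $P$ we have $f_P=(1-\beta)b_z$ and $g_P=h_z\beta(1-\beta)^{-1}f_P$, and we attach it to $0$ with density $h_z\beta(1-\beta)^{-1}$. Join $b_z$ to $0$ with conductance $h_z$. The second identity in \eqref{eq:hubs} then follows from \eqref{eq:y}. Since $\sum w_zb_z=0$, it remains true if we subtract $\epsilon w_z$ from these conductances and join each $b_z$ to each $b_{z'}$ with conductance $\epsilon w_zw_{z'}/\sum w$. Now all conductances are positive. Outside the incoming ports, $f_P$ lies in the convex hull of our points. Hence (A2) holds.

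The next lemma provides (A3), compatibly between neighbors.

\begin{lemma}\label{lem:forms}
There are linear maps $a_P$ from $\mathcal Y_P$ to smooth $1$-forms on $\partial P$ with
\[
da_P(y)=g_P(y)\,dS,\qquad \int_{\partial P}a_P(y)\wedge a_P(y')=0 .
\]
If $y$ satisfies \eqref{eq:y} everywhere, then on a face between conducting cells $a_P(y)-a_{P'}(y)$ has the form $d\sum t_z\chi_z$ with constants $t_z$. So does $a_P(y)$ on a face shared with a resonant cell.
\end{lemma}

\begin{proof}
Orient a face and its edges $\tau$. There are smooth $1$-forms $W_\tau$ on the face that vanish on the sectors and near the other edges, such that $W_\tau=d\chi_z$ near $\tau$ and $W_\tau-W_{\tau'}=d\chi_z$ when $\tau$ ends and $\tau'$ begins at $z$. Indeed, choose one of them with a cutoff and define the others by the last relation. They have a common differential $\varpi$ of integral $1$. For each port $p$ choose a $1$-form $\Theta_p$ with $d\Theta_p=\beta\,dS-\varpi$, supported in the interior of the face and away from the sectors at the other corners.

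Let $g$ be the $2$-form $g_P\,dS$ on the face, which is the same for both adjacent cells. For numbers $e_\tau$ with $\sum e_\tau=\int g$, the form
\begin{equation}\label{eq:face}
\sum_\tau e_\tau W_\tau+\sum_p\Big(\int_pg\Big)\Theta_p+\sum_p\lambda_p(y)\,d\beta_p
\end{equation}
has differential $g$. Here $\beta_p$ is the bump function of $p$, and $\lambda_p$ is a linear function, still to be chosen, of the variables at the corner of $p$. Two choices of $(e_\tau)$ give forms that differ by some $d\sum t_z\chi_z$. On a face without ports, \eqref{eq:face} is itself of this form.

Since $\int_{\partial P}g_P=0$, we can choose numbers $e_\tau(y)$ on the oriented edges of $\partial P$, linear in $y$, with the correct sum around every face. The forms \eqref{eq:face} then fit together to a smooth form $a_P(y)$. It remains to make $\mathcal B(y,y')=\int a_P(y)\wedge a_P(y')$ vanish. We use
\begin{equation}\label{eq:stokes}
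\int d\phi\wedge a_P(y')=-\int\phi\,g_P(y')\,dS .
\end{equation}

Let $\mathcal Z_z\subset\mathcal Y_P$ consist of the families supported at $z$ with $y_{z,P}=0$. For $y\in\mathcal Z_z$, the function $g_P(y)$ is supported in $U_z$ and has integral zero. Thus $a_P(y)=a^0+d\phi$ with $a^0$ supported in $U_z$. For $z'\ne z$ the form $a_P(y)$ vanishes on $U_{z'}$, so $\phi$ is constant there. By \eqref{eq:stokes}, $\mathcal B(\mathcal Z_z,\mathcal Z_{z'})=0$.

On $\mathcal Z_z\times\mathcal Z_z$, the form $\mathcal B$ does not depend on the choice of the $e_\tau$, again by \eqref{eq:stokes}. The functions $\lambda_p$ contribute
\[
h_z\int\beta^2dS\ \sum_p\big(\lambda_p(y')\,y_{z,P'}-\lambda_p(y)\,y'_{z,P'}\big),
\]
where the sum is over the ports at $z$ from some $P'$ into $P$. The $y_{z,P'}$ span the dual of $\mathcal Z_z$, so these $\lambda_p$ can be chosen to make $\mathcal B$ vanish there. Each port leads into only one cell, so the choices do not conflict.

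Now $\mathcal B$ vanishes on the common kernel of the functionals $y_{z,P}$. Therefore
$\mathcal B(y,y')=\sum_zw_z\big(t_z(y')\,y_{z,P}-t_z(y)\,y'_{z,P}\big)$ for some linear functions $t_z$. Changing the $e_\tau$ so as to add $d\sum t_z(y)\chi_z$ to $a_P(y)$ removes this expression, by \eqref{eq:flux} and \eqref{eq:stokes}.
\end{proof}

In the chart of $P$, the equation $\nabla\wedge F=k\gamma F$ becomes $\nabla\wedge F=kh_P\gamma GF$, where $G$ depends only on the shape of $P$. Apply Proposition \ref{prop:cell} with the parameter $kh_P$ to the data $(f_P,g_P/h_P,a_P/h_P)$. For $0<|k|\le k_o$ we obtain a coefficient $\gamma$ in $P$ and a linear family of solutions $F_P(y)$, $y\in\mathcal Y_P$, with
\begin{equation}\label{eq:FP}
F_P(y)|_{\mathrm{tan}}=df_P(y)+ka_P(y),\qquad \|F_P(y)\|_{L^2(P)}^2\le Ch_P|y|_P^2 .
\end{equation}
Here $|y|_P$ is the norm of the variables at the corners of $P$.

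\subsection{Resonant cells}

In a resonant cell we want nonconstant potentials with no flux at all. This is excluded by (A2), and we get around it by cutting holes.

\begin{lemma}\label{lem:resonant}
If $k_o$ is small and $k_o/2\le|k|\le k_o$, then each resonant cell $P$ carries a coefficient $\gamma$, bounded above and below in terms of $k_o$, such that for every corner $z\in P$ the equation $\nabla\wedge F=k\gamma F$ has a solution in $P$ with tangential trace $d\chi_z$.
\end{lemma}

\begin{proof}
Let $N$ be the number of corners, and let $(e_z)$ be the standard basis of $\R^N$. Choose disjoint closed balls $B_z$ of equal radius $r$ in a part of $P$ where the chart is a diffeomorphism. In the chart, $P\setminus\bigcup B_z$ is a smooth simply connected domain.

On $\partial P$ put $f=\sum\chi_ze_z$, $g=0$ and $a=0$. On $\partial B_z$ use the Euclidean area element, let $s$ be the third component of the outer unit normal of $B_z$, and put
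\[
f=6s\,e_z,\qquad g=5s\,e_z .
\]
There let $a$ be the multiple of $(\star ds)\,e_z$ with $da=g\,dS$. Conditions (A1) and (A3) are clear. For (A2) use Lemma \ref{lem:hubs} with the points $\pm e_z$, attached to $\partial B_z$ with densities $(1\pm s)/2$. The first identity in \eqref{eq:hubs} holds. The left-hand side of the second equals $\pm2\pi r^2e_z$, so it holds with all $c_{lm}=\pi r^2/N$. On $\partial P$ the function $f$ lies in the convex hull of these points. Proposition \ref{prop:cell} thus gives $\gamma$ and solutions $F_z$ outside the balls. The trace of $F_z$ on $\partial B_{z'}$ vanishes for $z'\ne z$, and we extend $F_z$ by zero into those balls.

To fill $B_z$, take its center as the origin. Let $j_1$ be the spherical Bessel function, $u(t)=tj_1(t)$, and $\psi=j_1(\lambda|x|)x_3/|x|$. The field
\[
F=\nabla\wedge\nabla\wedge(x\psi)+\lambda\nabla\wedge(x\psi)
\]
satisfies $\nabla\wedge F=\lambda F$. Its tangential trace is $u'(\lambda r)\,ds$ plus a multiple of $\star ds$, and $\nabla\wedge F$ has outer normal component $2u(\lambda r)s/r^2$. The perforated domain induces the opposite orientation on $\partial B_z$. Hence $6F/u'(\lambda r)$ has the same trace as $F_z$ exactly when
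\[
\frac{u(\lambda r)}{u'(\lambda r)}=-\frac{5kr^2}{12}.
\]
Let $t_o$ be the first positive zero of $j_1$. Since $u/u'$ has simple zeros at $\pm t_o$, for small $k$ there is a solution with $\lambda r$ close to $t_o\operatorname{sign}k$. Set $\gamma=\lambda/k$ in $B_z$.
\end{proof}

Fix $k_o$, and put $\gamma=1$ in $D$ and in all remaining cells. For each $k$ with $k_o/2\le|k|\le k_o$ we have now defined $\gamma$ almost everywhere, with $K^{-1}\le\gamma\le K$ for an absolute constant $K$.

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:shield}]
In this proof $P$ denotes a conducting cell, and constants may depend on $n$. Choose in each $P$ a divergence free field with normal trace $g_P(y)$ that is linear in $y$ and bounded by $C|y|_P/h_P$. For example, solve a Neumann problem in the chart. Given $y$ satisfying \eqref{eq:y} and $B\in L^2(D)^3$, let $\mathcal D(y,B)$ equal these fields in the conducting cells, $B$ in $D$, and zero elsewhere. It is divergence free outside $\overline D$. Let $\mathcal H$ be the Hilbert space of pairs with
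\[
\|(y,B)\|^2=\sum_Ph_P|y|_P^2+\|B\|_{L^2}^2<\infty
\]
for which $\mathcal D(y,B)$ is divergence free in all of $\R^3$.

\emph{Step 1: the vector potential.} For $(y,B)\in\mathcal H$ let $A=\nabla\wedge(-\Delta)^{-1}\mathcal D(y,B)$. Then $\nabla\wedge A=\mathcal D(y,B)$ and $\|A\|_{H^1(\R^3)}\le C\|(y,B)\|$. By interior elliptic estimates, $A$ is continuous outside $\overline D$, and
\begin{equation}\label{eq:supA}
h_P^3\sup_P|A|^2\le C\int_{P^*}|A|^2+Ch_P^3|y|_{P^*}^2,
\end{equation}
where $P^*$ is the union of the cells meeting $P$. The form $A|_{\mathrm{tan}}-a_P(y)$ is closed on $\partial P$. It therefore equals $d\theta_P$ for a Lipschitz function $\theta_P$, which we normalize by $\sum_zw_z\theta_P(z)=0$. Its Lipschitz constant is at most $C(\sup_P|A|+|y|_P)$.

By \eqref{eq:supA} and the embedding $H^1\subset L^6$, the sum $\sum h_P\sup|\theta_P|^2$ over the cells with $h_P\le\epsilon$ is at most $C\epsilon^{2/3}\|(y,B)\|^2$. Together with Rellich's theorem, this shows that
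\begin{equation}\label{eq:compact}
(y,B)\mapsto\big(A|_D,\ (h_P^{1/2}\theta_P(z))_{P,z}\big)\in L^2(D)^3\times\ell^2
\end{equation}
is compact.

\emph{Step 2: the scalar potential.} Extend the $\chi_z$ to a Lipschitz partition of unity in each $P$ by coning. Let $\mathcal U$ be the space of $u\in H^1(\Omega_c)$ that have the form $\sum u_z\chi_z$ in the conducting cells, modulo constants. Write $\bar u_P$ for the mean of the $u_z$, $z\in P$, with weights $w_z$. The quadratic form $\int_D|\nabla u|^2+\sum_P\sum_zw_z(u_z-\bar u_P)^2$ is equivalent to $\int_{\Omega_c}|\nabla u|^2$. So for $J\in L^2(D)^3$ there is a unique $u\in\mathcal U$ such that
\[
B'=\nabla u+kA+J,\qquad y'_{z,P}=\bar u_P-u_z-k\theta_P(z)
\]
satisfy
\begin{equation}\label{eq:galerkin}
\int_DB'\cdot\nabla v-\sum_P\sum_zw_zy'_{z,P}(v_z-\bar v_P)=0\qquad(v\in\mathcal U).
\end{equation}
The second condition in \eqref{eq:y} holds for $y'$ by definition, and the first follows by taking $v=\chi_z$.

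We check that $(y',B')\in\mathcal H$. Let $\varphi$ be smooth, and let $v\in\mathcal U$ equal $\varphi$ in $D$, with $v_z=\varphi(z)$. By \eqref{eq:flux} and \eqref{eq:galerkin}, $\int\mathcal D(y',B')\cdot\nabla v=0$. The function $\varphi-v$ is Lipschitz and vanishes in $D$. Cutting it off near $\partial D$ shows that $\int_{\Omega_c}\mathcal D(y',B')\cdot\nabla(\varphi-v)=0$ too.

Thus $(y',B')=k\mathcal T(y,B)+\mathcal SJ$, where $\mathcal S$ is bounded, $\mathcal T$ is compact on $\mathcal H$ by \eqref{eq:compact}, and neither depends on $k$. The operator $I-k\mathcal T$ is invertible for all but finitely many $k$ with $|k|\le k_o$. We choose such a $k$, of the prescribed sign and with $|k|\ge k_o/2$, and take the corresponding $\gamma$. For every $J$ there is then a pair with $(y',B')=(y,B)$.

\emph{Step 3: the solution.} For this pair define $\tilde u=f_P(y)-k\theta_P+\bar u_P$ on $\partial P$. It equals $u_z$ at each corner. By Lemma \ref{lem:forms}, the definitions from two cells differ on their common face by a function $\sum t_z\chi_z$. This function vanishes at the corners, so the definitions agree.

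On $\partial P$ the function $\tilde u-u$ vanishes at the corners and has Lipschitz constant at most $C(|y|_P/h_P+\sup_P|A|)$. Extend it into $P$ with a comparable constant. By \eqref{eq:supA}, both $\nabla(\tilde u-u)$ and $(\tilde u-u)/\operatorname{dist}(\cdot,D)$ are square integrable over the conducting cells. So setting $\tilde u=u$ in $D$ gives $\tilde u\in H^1(\Omega_c)$.

The field $\tilde F=\nabla\tilde u+kA$ belongs to $\Hcurl(\Omega_c)$. In $D$ it satisfies $\nabla\wedge\tilde F=kB=k(\tilde F+J)$. On $\partial P$ its tangential trace is $df_P(y)+ka_P(y)$. Replace it in each $P$ by $F_P(y)$. The changes lie in $\Hcurl^0(P)$, and their norms are square summable by \eqref{eq:FP}. We obtain $F\in\Hcurl(\Omega_c)$ with $\nabla\wedge F=k(\gamma F+J)$ in $\Omega_c$.

In the simply connected exterior of $\Omega_c$ we have $A=\nabla\vartheta$, so the trace of $F$ on $\partial\Omega_c$ is $d(\tilde u+k\vartheta)$. The faces in $\partial\Omega_c$ have no ports. By Lemma \ref{lem:forms}, therefore, $\tilde u+k\vartheta=\sum u_z'\chi_z$ on $\partial\Omega_c$, where the $u_z'$ are its values at the corners. Put $u_z'=0$ at the corners outside $\overline{\Omega_c}$. In each resonant cell let $F$ be the solution from Lemma \ref{lem:resonant} with trace $d\sum u_z'\chi_z$, and put $F=0$ in the remaining cells. The traces match on all faces, so $F$ is the required solution.
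\end{proof}

\section{Nonuniqueness of the parameters}\label{sec:nonunique}

We first restate Theorem \ref{thm:shield} as a property of the shell alone.

\begin{lemma}\label{lem:decouple}
Let $k$ and $\gamma$ be as in Theorem \ref{thm:shield}, and let $S=\{n<|x|_\infty<n+3\}$. For every solution $F\in\Hcurl(S)$ of $\nabla\wedge F=k\gamma F$ there is a solution with the same tangential trace on the outer boundary of $S$ and zero tangential trace on the inner boundary.
\end{lemma}

\begin{proof}
We may assume that $F$ is real. Write $F_J$ for the solution in Theorem \ref{thm:shield} with source $J$. Extend $F$ to an $\Hcurl$ field on $\{|x|_\infty<n+3\}$. Then $\nabla\wedge F=k(\gamma F+J)$ for some $J\in L^2(D)^3$. The field $\tilde F=F-F_J$ solves the homogeneous equation in this cube and has the same outer trace as $F$. For every $J'\in L^2(D)^3$,
\[
0=\int(\nabla\wedge\tilde F)\cdot F_{J'}-\tilde F\cdot(\nabla\wedge F_{J'})=-k\int_D\tilde F\cdot J' .
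\]
Hence $\tilde F=0$ in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Q'=\{|x|_\infty<L_0\}$ and $Q=\{|x|_\infty<L\}$. List all pairs of a frequency in $\mathcal W$ and a sign as $(\omega_j,\pm_j)$, $j=1,2,\dots$, and put $\kappa_j=\omega_j\sqrt{\varepsilon_o\mu_o}$. Choose $c>0$ so small that
\[
3c\sum_j\kappa_j^{-1}<\min\{L_0,\ L-L_0\}.
\]
Define successively
\[
n_j=\lceil L_{j-1}\kappa_j/c\rceil,\qquad h_j=L_{j-1}/n_j,\qquad L_j=L_{j-1}+3h_j .
\]
Then $c/2\le\kappa_jh_j\le c$, and the shells $S_j=\{L_{j-1}<|x|_\infty<L_j\}$ are disjoint and contained in $Q\setminus Q'$. Let $k_j$ and $\gamma_j$ be given by Theorem \ref{thm:shield} for $n_j$ and the sign $\pm_j$. Put
\[
q(x)=\frac{|k_j|}{\kappa_jh_j}\,\gamma_j(x/h_j)\quad\text{in }S_j,
\]
and $q=k_o/c$ in the rest of $Q\setminus Q'$. Then $k_o/(2cK)\le q\le2k_oK/c$, so we may take $C_o=4K^2$.

Let $\omega\in\mathcal W$, and let $(E,H)$ solve \eqref{eq:ME} for the first medium. In $Q\setminus\overline{Q'}$ the fields $F^\pm$ satisfy \eqref{eq:split}. Let $S^+$ and $S^-$ be the shells belonging to $(\omega,+)$ and $(\omega,-)$. After a dilation, the equation for $F^\pm$ in $S^\pm$ is that of Lemma \ref{lem:decouple}. Replace $F^\pm$ in $S^\pm$ by the solution given there, replace it by zero in the cube enclosed by $S^\pm$, and leave it unchanged outside.

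The new fields lie in $\Hcurl(\Omega)$, satisfy \eqref{eq:split} in $Q\setminus\overline{Q'}$, vanish in $Q'$, and agree with the old ones near $\partial Q$ and outside $Q$. The corresponding pair $(\tilde E,\tilde H)$ therefore solves \eqref{eq:ME} whatever the parameters in $Q'$ are, and in particular for the second medium. It has the same Cauchy data as $(E,H)$. Exchanging the two media finishes the proof.
\end{proof}

\end{document}
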